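\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\id}{id}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\R}{{\mathcal R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{org}{Organization of the article}

\begin{document}
\title{Existence of taut foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

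\begin{abstract}
We prove that every smooth foliation of dimension at least three and codimension at least two on a closed manifold is homotopic and concordant to a taut foliation, that is, to one whose leaves are minimal submanifolds for some Riemannian metric. Hence, in this range, Thurston's existence theorem holds for foliations by minimal submanifolds. The corresponding result in codimension one is due to Meigniez. As applications, we characterize the homotopy classes of plane fields which contain a taut foliation, and we show that tautness puts no restriction on secondary characteristic classes.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
A foliation is {\em taut} when its leaves are minimal submanifolds for some Riemannian metric on the ambient manifold. Rummler~\cite{Rummler}, Sullivan~\cite{Sullivan} and Haefliger~\cite{Haefliger} found criteria for a given foliation to be taut. For Riemannian foliations the theory is now well understood. On a closed manifold, the only obstruction is a class in basic cohomology, by the work of Masa~\cite{Masa} and \'Alvarez L\'opez~\cite{Alvarez}. The mean curvature form can be made basic and closed even when this class is nonzero. This was shown by Dom\'inguez~\cite{Dominguez} on closed manifolds and by Nozawa and Royo Prieto~\cite{NR} for transversally complete flows. Nozawa~\cite{Nozawa} then proved it for all complete Riemannian foliations, answering the question asked in~\cite{NR}.

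These results concern a foliation which is already given. They leave open the existence problem, which goes back to Gluck~\cite{Gluck} in the case of flows: {\em which closed manifolds, and which homotopy classes of plane fields on them, carry a taut foliation?}

If tautness is not required, the answer is given by Thurston's theorems~\cite{Thurston1,Thurston2}. Tautness can be a strong additional constraint. For instance, Novikov's theorem~\cite{Novikov} implies that $S^3$ has no taut foliation of codimension one. In the positive direction, closed manifolds of odd dimension carry taut flows~\cite{Gluck}, even in every homotopy class~\cite{Cardona}, and there is the following result in codimension one.

\begin{theorem}[Meigniez~\cite{Meigniez1}]\label{thm:meigniez}
On a closed connected manifold of dimension at least four, every transversally oriented hyperplane field is homotopic to a foliation with dense leaves, and hence to a taut foliation.
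\end{theorem}

In higher codimension, density of the leaves does not imply tautness, as horocycle flows show. Moreover, Thurston's construction and its recent version~\cite{Meigniez2} fill holes with pieces of Reeb type, and such pieces obstruct tautness (compare Remark~\ref{rem:local}). To our knowledge, no general existence theorem for taut foliations was known when the dimension and the codimension are both at least two.

\subsection{Main result}
All objects in this article are of class $C^\infty$. Two foliations of $M$ are {\em homotopic} if their tangent plane fields are homotopic. They are {\em concordant} if they are the restrictions of a Haefliger structure on $M\times[0,1]$ to its two ends.

\begin{theorem}\label{thm:main}
Let $\F$ be a foliation of dimension $p\geq 3$ and codimension $q\geq 2$ on a closed manifold $M$. Then $\F$ is homotopic and concordant to a taut foliation. The latter can be chosen to coincide with $\F$ outside a set of arbitrarily small volume.
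\end{theorem}

No orientability is assumed. Together with Theorem~\ref{thm:meigniez}, this shows that for leaves of dimension at least three, the existence problem for taut foliations has the same answer as the one for arbitrary foliations (transversally oriented, if $q=1$).

\begin{remark}
Our method uses $p\geq 3$ in an essential way, and we do not settle the cases $p=1$ and $p=2$. Also, the foliations we construct have compact leaves contained in balls. So they are taut, but they are not calibrated by a closed form.
\end{remark}

\begin{question}
Is every $2$-plane field on a closed manifold of dimension at least four homotopic to a taut foliation?
\end{question}

\subsection{Idea of the proof}
We first enrich the holonomy of $\F$ by inserting plugs. Each plug contains a compact union of leaves, its {\em wall}, and it traps some other leaves behind the wall. A foliation with such a plug is never taut, because the plug contains discs in leaves with bounded boundary and unbounded volume.

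The main step is to find disjoint embedded transverse tori which meet every leaf outside the walls, including the trapped ones (Proposition~\ref{prop:tori}). For this we insert a second family of plugs. Each family supplies the holonomy needed to reach the leaves trapped by the other.

Along these tori we then insert plugs of another kind, which trap nothing. They create so much holonomy that every $1$-form on the tori becomes a sum of coboundaries. The leaves are already minimal near the walls, and the mean curvature can now be cancelled everywhere else.

Several ingredients come from earlier work. Plugs in disjoint flow boxes go back to Wilson~\cite{Wilson}. Filling holes with the help of the simplicity of diffeomorphism groups is Thurston's method~\cite{Thurston1}. Making the leaves dense outside the holes, and then leading closed transversals through the holes, is modelled on Meigniez's argument in codimension one~\cite{Meigniez1}. Our plugs along tori are a variant of turbulization in the style of Lawson~\cite{Lawson}. The cancellation of the mean curvature is Haefliger's argument~\cite{Haefliger}.

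\subsection{Applications}

\subsubsection{Plane fields}
Thurston~\cite{Thurston1} proved that a plane field of codimension at least two is homotopic to a foliation if and only if its normal bundle is the normal bundle of a Haefliger structure. So Theorem~\ref{thm:main} gives the following.

\begin{corollary}\label{cor:plane}
Let $\xi$ be a field of $p$-planes on a closed $n$-manifold $M$, where $3\leq p\leq n-2$. Then $\xi$ is homotopic to a taut foliation if and only if $TM/\xi$ is isomorphic to the normal bundle of a Haefliger structure.
\end{corollary}

A trivial bundle is the normal bundle of a constant Haefliger structure. Using Theorem~\ref{thm:meigniez} for $q=1$, we obtain the next statement.

\begin{corollary}
If a closed $n$-manifold has $q$ everywhere independent vector fields, where $1\leq q\leq n-3$, then it has a taut foliation of codimension $q$. In particular, $S^{4k+3}$ has taut foliations of codimensions $1$, $2$ and $3$ for every $k\geq1$.
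\end{corollary}

\subsubsection{Characteristic classes}
Secondary characteristic classes, such as the Godbillon--Vey class, are invariant under concordance.

\begin{corollary}
Given a foliation of dimension $p\geq3$ and codimension $q\geq2$ on a closed manifold, there is a taut foliation of the same manifold with the same secondary characteristic classes.
\end{corollary}

Theorem~\ref{thm:main} applies in particular to Riemannian foliations with nonzero \'Alvarez class. Thus that obstruction to tautness disappears once homotopies through arbitrary plane fields are allowed.

\begin{org}
Section~\ref{sec:2} fixes the terminology and gives the criterion for tautness that we use. The plugs are constructed in Section~\ref{sec:3} and the transverse tori in Section~\ref{sec:4}. The proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:5}.
\end{org}

\section{Fundamental notions}\label{sec:2}

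From now on $p\geq3$ and $q\geq2$. We write $D^k$ for the closed unit ball of $\RR^k$, and $\TT^q=\RR^q/\ZZ^q$.

\subsection{Transversals and boxes}
A {\em transversal} is an embedded $q$-dimensional submanifold transverse to $\F$. A {\em box} is an embedding $D^p\times T\to M$, where $T$ is a compact $q$-manifold, possibly with boundary, such that each {\em plaque} $D^p\times\{x\}$ is sent into a leaf. We identify a box with its image and call the foliation by plaques {\em horizontal}. By the exponential map of the leaves, a compact transversal with trivial normal bundle is the centre $\{0\}\times T$ of arbitrarily thin boxes.

The plaques of finitely many disjoint boxes form, in each leaf, a locally finite family of disjoint closed balls. Since $p\geq 2$, we get the following fact, which will be used several times.
\begin{itemize}
\item[$(*)$] If finitely many disjoint boxes are removed, what is left of each leaf is connected, and it is adjacent to each plaque removed from that leaf.
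\end{itemize}

\subsection{Mean curvature}
The mean curvature form $\kappa$ is a section of the conormal bundle $\nu^*\F$. It depends only on the volume density $\mu$ of the leaves and on the orthogonal complement of $T\F$. Locally, let $\chi$ be the characteristic form, which restricts to the volume form of the leaves and has this complement as its kernel. Rummler's formula~\cite{Rummler} reads
\begin{equation}\label{eq:rummler}
\kappa(X)=-d\chi(X,E_1,\dots,E_p)\;,
\end{equation}
where $E_1,\dots,E_p$ is a positive orthonormal frame of $T\F$.

We call a decomposable $p$-form $\chi$ a {\em taut form} if it is nowhere zero on $T\F$ and $d\chi$ vanishes whenever $p$ of its arguments are tangent to $\F$. Such a form is the characteristic form of some metric, and then $\kappa=0$ by~\eqref{eq:rummler}.

Take a foliated chart $(y,x)\in\RR^p\times\RR^q$ in which $\mu=m\,|dy|$ and the complement is spanned by the fields $\partial_{x_a}+\sum_iA_a^i\partial_{y_i}$. Then~\eqref{eq:rummler} becomes
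\[
\kappa=-\frac1m\sum_a\Big(\partial_{x_a}m+\sum_i\partial_{y_i}(mA^i_a)\Big)dx_a\;.
\]
So if we keep $\mu$ and add a section $\sigma$ of $\nu^*\F\otimes T\F$ to the complement, then $\kappa$ is replaced by $\kappa-\Div\sigma$, where
\begin{equation}\label{eq:div}
\Div\sigma=\frac1m\sum_{a,i}\partial_{y_i}(m\sigma_a^i)\,dx_a\;.
\end{equation}

\subsection{A criterion for tautness}
A {\em holonomy diffeomorphism} of a closed transversal $S$ is a diffeomorphism of $S$ whose germ at each point is the holonomy of a path in a leaf. The following is a relative form of the argument in~\cite{Haefliger}.

\begin{proposition}\label{prop:criterion}
Let $Z$ be a compact union of leaves of a foliation $\F$ of a closed manifold $M$. Assume the following.
\begin{enumerate}
\item The restriction of $\F$ to some neighborhood of $Z$ is taut.
\item There are closed transversals $S_0,\dots,S_l\subset M\setminus Z$ whose union meets every leaf of $M\setminus Z$.
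\item Every $1$-form on $S_j$ is a finite sum of forms $h^*\eta-\eta$, where $\eta\in\Omega^1(S_j)$ and $h$ is a holonomy diffeomorphism of $S_j$.
\end{enumerate}
Then $\F$ is taut.
\end{proposition}

\begin{proof}
Put $U=M\setminus Z$. By (1), there is a metric on $M$ whose mean curvature form $\kappa$ has compact support in $U$. It suffices to write $\kappa=\Div\sigma$ with $\sigma$ compactly supported in $U$. Let $\mathcal H$ be the space of sections of $\nu^*\F$ with compact support in $U$, modulo the forms $\Div\sigma$ of this kind. We show that $\mathcal H=0$.

Let $\alpha$ be a section of $\nu^*\F$ supported in the interior of a box $D^p\times E\subset U$. Integrating $\alpha\mu$ over the plaques gives a compactly supported $1$-form $\beta$ on $\Int E$, and every such $\beta$ arises in this way. If $\beta=0$, then $\alpha$ is a divergence, by~\eqref{eq:div} and the Poincar\'e lemma with compact supports and parameters. Hence the class of $\alpha$ in $\mathcal H$ depends only on $\beta$. Denote it by $[\beta]$.

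By passing along a chain of overlapping boxes, we see that $[\beta]$ does not change when a form $\beta$ with small support is transported by holonomy. Partitions of unity and (2) now show that $\mathcal H$ is spanned by the classes $[\beta]$ with $\beta\in\Omega^1(S_j)$. They also show that $[h^*\eta]=[\eta]$ for every holonomy diffeomorphism $h$ of $S_j$. So $\mathcal H=0$ by (3).
\end{proof}

\subsection{Twists}
Let $V\cong S^1\times D^{q-1}$ be a solid torus in the interior of a $q$-manifold $T$, with coordinates $(\theta,w)$, where $\theta\in\RR/2\pi\ZZ$. A {\em twist} with solid torus $V$ is a diffeomorphism of $T$ which is the identity outside $V$ and has the form
\begin{equation}\label{eq:twist}
(\theta,w)\longmapsto(\theta+2\pi f(w),w)
\end{equation}
on $V$, where $f(w)=0$ for $|w|\geq1/2$. For an open set $E\subset\Int T$, let $\Diff_0(E)$ be the group of diffeomorphisms which are isotopic to the identity by an isotopy with compact support in $E$.

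\begin{lemma}\label{lem:twists}
Let $E_1,\dots,E_k$ be open balls in $\Int T$. Every element of $\Diff_0(\bigcup_jE_j)$ is a product of twists, each of which has its solid torus in some $E_j$.
\end{lemma}

\begin{proof}
By the fragmentation lemma, $\Diff_0(\bigcup_jE_j)$ is generated by the groups $\Diff_0(E_j)$. By a theorem of Thurston, each of these groups is simple. For both facts see~\cite{Thurston3} and~\cite[Chapter~2]{Banyaga}. Since $q\geq2$, the twists with solid torus in $E_j$ generate a nontrivial normal subgroup of $\Diff_0(E_j)$.
\end{proof}

\section{Plugs}\label{sec:3}

\subsection{Definition of plugs}
Let $(r,\phi)$ be polar coordinates on $\CC$, and let $\DD=\{r\leq1\}$. A {\em model} is a two-dimensional foliation $\R$ of $\CC\times T$ with two properties. First, it is horizontal, that is, tangent to $\CC$, near $\CC\times\partial T$. Second, on $\{r\geq1\}$ it is spanned by $\partial_r$ and $\partial_\phi+Y$, for a vector field $Y$ on $T$ which vanishes near $\partial T$. Its {\em monodromy} is $\exp(2\pi Y)$.

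A map $\Phi\colon D^p\to\CC$ is {\em admissible} if it is constant near $\partial D^p$ and $\Phi^{-1}(\DD)$ is a submanifold $N\times\DD$ of $\Int D^p$ on which $\Phi$ is the projection. Here $N$ is a nonempty closed $(p-2)$-manifold.

There is an admissible map with $N=S^{p-2}$. To get one, start from $y\mapsto|y|^2-\frac14+iy_p$. Modify it on $\{|y|>3/4\}$, keeping its real part positive there, so that it equals $1$ near $\partial D^p$. Then multiply it by a large constant. We use this map unless another one is specified.

For admissible $\Phi$, the map $\Phi\times\id\colon D^p\times T\to\CC\times T$ is transverse to $\R$. Indeed, it is a submersion where $|\Phi|\leq1$, and $\R$ is transverse to the fibers $\{z\}\times T$ where $|z|\geq1$. The pull-back of $\R$ is a foliation of codimension $q$ of $D^p\times T$ which is horizontal near the boundary. We call it a {\em plug}. To {\em insert} it in a box is to substitute it for the horizontal foliation. The {\em hole} of the plug is $N\times\DD\times T$. On the hole, the leaves are the products of the components of $N$ with the leaves of $\R|_{\DD\times T}$.

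\begin{lemma}\label{lem:plug}
\begin{enumerate}
\item Inserting a plug does not change the concordance class.
\item Suppose that $T\R$ is homotopic to the horizontal field through $2$-plane fields which are horizontal near $\CC\times\partial T$ and transverse to the fibers over $\{r\geq1\}$. Then inserting the plug does not change the homotopy class.
\item Outside the hole, the plug is a flat $T$-bundle over the connected manifold $D^p\setminus(N\times\DD)$. The monodromy of $\R$ is the holonomy of a loop based at a point of $\partial D^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), deform $\Phi$ linearly to its constant boundary value, and pull $\R$ back to a Haefliger structure on $D^p\times T\times[0,1]$. For (2), pull the homotopy back by $\Phi\times\id$, which is transverse to all its plane fields. Both constructions are stationary near the boundary of the box. For (3), note that $N$ has codimension two, and take a loop which goes once around a disc $\{\mathrm{pt}\}\times\DD$.
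\end{proof}

Several plugs can be inserted in one box $D^p\times T$ by using disjoint round balls in $D^p$ in place of $D^p$. By (3), any product of their monodromies is then the holonomy of a loop which avoids the holes.

\subsection{Creating a transverse torus}

\begin{lemma}\label{lem:torus}
By inserting a plug in a given box, we can produce a foliation which is homotopic and concordant to $\F$ and has a transversal $S_0\cong\TT^q$ with trivial normal bundle.
\end{lemma}

\begin{proof}
Take a solid torus $V\subset\Int T$ with coordinates $(\theta,w)$. Put $W=(0,1)\times\Int D^{q-1}$, with coordinates $(r,w)$, and choose an embedded hypersurface $\Sigma\cong\TT^{q-1}$ in $W$. Let $X$ be a vector field on $W$ which is transverse to $\Sigma$ and equals $\partial_r$ outside a compact set. Let $h\geq0$ be a compactly supported function on $W$ which is positive wherever $X\neq\partial_r$.

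The fields $A=X+h\partial_\theta$ and $B=\partial_\phi$ are independent and commute. Extended horizontally, they define a model. The fields $(1-t)\partial_r+tA$ vanish nowhere for $0\le t\le 1$, so Lemma~\ref{lem:plug}-(2) applies.

Fix $n\in N$. The subset $\{n\}\times\{\phi=0,\ (r,w)\in\Sigma\}$ of the hole is a transversal diffeomorphic to $\Sigma\times S^1$. Its normal bundle is framed by $A$, $B$ and a basis of $T_nN$.
\end{proof}

\subsection{Twist plugs}
Consider the twist~\eqref{eq:twist}, and put
\[
K=\{(r,w)\mid 1/3\leq r\leq2/3,\ |w|\leq1/2\}\;.
\]
Choose a function $u(r,w)$ with values in $[0,1]$ which vanishes exactly on $K$ and equals $1$ outside a compact subset of $(0,1)\times\Int D^{q-1}$. Choose $\lambda(r)$ equal to $0$ for $r\leq1/3$ and to $1$ for $r\geq2/3$. The fields
\[
A=u\,\partial_r+(1-u)\,\partial_\theta\;,\qquad B=\partial_\phi+\lambda(r)f(w)\,\partial_\theta
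\]
are independent, and $[A,B]=u\lambda'f\,\partial_\theta=0$. Extended horizontally, they define a model whose monodromy is the given twist.

The resulting plug, with $N=S^{p-2}$, is called a {\em twist plug}. Its {\em wall} is the subset of the hole where $(r,w)\in K$. We fix a point $o\in N\times\{0\}\subset D^p$ and call it the {\em centre} of the plug.

\begin{lemma}\label{lem:twistplug}
A twist plug with solid torus $V$ has the following properties.
\begin{enumerate}
\item Inserting it changes neither the homotopy class nor the concordance class.
\item The wall is a compact union of leaves, and it has a taut neighborhood.
\item The plug is horizontal on $D^p\times(T\setminus V)$ and near $\{o\}\times T$.
\item If a point of the hole is not in the wall, then its leaf either leaves the hole or contains a point of $\{o\}\times V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), replace $u$ by $1-t(1-u)$ and $f$ by $tf$, and apply Lemma~\ref{lem:plug}. On the wall, the leaves are the products of $N$ with the tori on which $(r,w)$ is constant. The form $d\theta\wedge d\phi$ is closed and takes the value $1-u$ on $(A,B)$. So its product with a volume form of $N$ is a taut form near the wall. This proves (2), and (3) is clear.

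For (4), we may assume by (3) that the point lies over $V$. The flow of $A$ preserves $w$ and satisfies $\dot r=u$. If $|w|>1/2$ or $r>2/3$, the forward orbit leaves $\{r\leq1\}$. Otherwise $r<1/3$, and by moving backward we reach $r=0$. As $N$ is connected, the leaf then meets $\{o\}\times V$.
\end{proof}

\begin{remark}\label{rem:local}
For $|w|>1/2$, the leaf of the plug through $\partial D^p\times\{(\theta,w)\}$ is a disc. Its volume tends to infinity as $|w|$ decreases to $1/2$, while its boundary converges. The first variation formula shows that this cannot happen in a taut foliation. Hence twist plugs will have to be modified again, along closed transversals which cross these discs.
\end{remark}

\subsection{Cap plugs}
When $T$ is a torus, there are plugs which trap no leaf behind their wall.

\begin{lemma}\label{lem:cap}
For every nonzero $a\in\RR^q$ there is a plug in $D^p\times\TT^q$, called a {\em cap plug}, whose monodromy is the translation $R_a$ by $a$ and which has the following properties.
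\begin{enumerate}
\item Inserting it changes neither the homotopy class nor the concordance class.
\item Its hole contains a compact union of leaves, called the {\em wall}, which has a taut neighborhood.
\item The leaf of any point of the hole which is not in the wall leaves the hole.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be the constant vector field $a/2\pi$. Let $Y'$ be a constant field independent of $Y$, and let $\eta,\eta'$ be constant $1$-forms dual to $Y,Y'$. Choose $u(r)\in[0,1]$ vanishing exactly for $r\leq1/2$ and equal to $1$ for $r\geq3/4$. Choose $s(r)$ equal to $\pi/2$ for $r\leq1/8$ and to $0$ for $r\geq1/4$. The fields
\[
A=u\,\partial_r+(1-u)Y\;,\qquad B=\cos s\,(\partial_\phi+Y)+\sin s\,Y'
\]
are smooth and independent on all of $\CC\times\TT^q$. They commute because $us'=0$. So they define a model with monodromy $R_a$.

For any admissible $\Phi$, define the wall by $r\leq1/2$. It is a compact union of leaves, and (3) follows by flowing along $A$. Put
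\[
\chi=\eta\wedge(\cos s\,d\phi+\sin s\,\eta')\;.
\]
Then $\chi(A,B)=1-u$, which is positive near the wall, and
\[
d\chi=-s'\,\eta\wedge dr\wedge(-\sin s\,d\phi+\cos s\,\eta')\;.
\]
Where $s'\neq0$, the last two factors both vanish on $A$ and $B$. The manifold $N$ is orientable, since it has trivial normal bundle in $D^p$. Therefore the product of $\chi$ with a volume form of $N$ is a taut form near the wall. This proves (2).

It remains to choose $\Phi$ so that the homotopy class is preserved. First take an admissible map $\Phi_0\colon D^3\to\CC$. The tangent plane of the corresponding plug at $(y,x)\in D^3\times\TT^q$ does not depend on $x$. It is a $3$-plane in $\RR^3\oplus\RR Y\oplus\RR Y'=\RR^5$, and it equals $\RR^3$ for $y$ near $\partial D^3$. So it defines an element of
\[
\pi_3\big(\Gr_3(\RR^5)\big)\cong\pi_3\big(V_2(\RR^5)\big)\cong\ZZ/2\ZZ\;.
\]
Here the Stiefel manifold $V_2(\RR^5)$ is the unit tangent bundle of $S^4$.

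Let $\Phi_1\colon D^3\to\CC$ consist of two rescaled copies of $\Phi_0$ in disjoint balls, extended by their constant boundary value. The element defined by $\Phi_1$ is twice that of $\Phi_0$, hence zero. So the plane field $\xi_1$ of the plug defined by $\Phi_1$ is homotopic to the horizontal one relative to the boundary.

Finally, embed $S^{p-3}\times D^3$ in $\Int D^p$. Let $\Phi$ be $\Phi_1$ composed with the projection to $D^3$ on this subset, and constant elsewhere. This map is admissible. The plane field of its plug is $TS^{p-3}\oplus\xi_1$ on $S^{p-3}\times D^3\times\TT^q$ and is horizontal elsewhere. With Lemma~\ref{lem:plug}-(1), this proves (1).
\end{proof}

\section{Transverse tori through all leaves outside the walls}\label{sec:4}

This section is devoted to the main step of the proof.

\begin{proposition}\label{prop:tori}
Let $\F_1$ be a foliation of a closed connected manifold $M$ which has a transversal $S_0\cong\TT^q$ with trivial normal bundle. Then we can insert finitely many twist plugs, in disjoint boxes of arbitrarily small total volume, so that the following holds, where $Z$ is the union of their walls. The new foliation has pairwise disjoint transversals $S_0,\dots,S_l\subset M\setminus Z$, each diffeomorphic to $\TT^q$ and with trivial normal bundle, whose union meets every leaf of $M\setminus Z$.
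\end{proposition}

For $\rho>0$, let $T_\rho$ be the closed ball of radius $\rho$ centred at the origin of $\RR^q$. In this section $T=T_4$.

\subsection{The first family of plugs}
We first choose pairwise disjoint boxes $\tau=D^p\times\TT^q$, with centre $S_0$, and $B_1,\dots,B_k$, each of the form $D^p\times T$. We require that every leaf meets $D^p\times\Int T_1$ in some $B_i$.

To do so, cover $M$ by finitely many foliated charts and treat them one at a time. In a given chart, each plaque contains a point $(y,x)$ which lies neither on $S_0$ nor on the transversal balls already chosen. A small transversal ball $\{y\}\times E$ centred at this point also avoids them. Identify $E$ with $T$ by a similarity. After shrinking the charts slightly, compactness gives finitely many such balls whose parts $\Int T_1$ meet all plaques. They become pairwise disjoint after perturbing the points $y$. Finally, thicken $S_0$ and all these balls to thin disjoint boxes.

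Next, take vectors $v_1,\dots,v_n$ which generate a dense subgroup of $\RR^q$ and satisfy $\sum|v_j|<1/10$. Take elements of $\Diff_0(\Int T_2)$ which agree on $T_{3/2}$ with the translations by the $v_j$. Any integer combination of the $v_j$ can be reached by steps $\pm v_j$ which stay within $\sum|v_j|$ of a straight segment. Hence, under the group generated by these diffeomorphisms, the orbit of each point of $\Int T_1$ meets every nonempty open subset of $\Int T_1$. By Lemma~\ref{lem:twists}, there are finitely many twists, with solid tori in $\Int T_2$, which generate a group $\Gamma$ with the same property.

In each $B_i$, insert a twist plug $P$ for each of these twists, using disjoint balls $\Delta_P\subset\Int D^p$. These plugs form the {\em first family}. Let $\F_2$ be the new foliation, and let $O$ be the complement in $M$ of the holes. The leaves of $\F_2|_O$ are called {\em outer leaves}.

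\begin{lemma}\label{lem:outer}
Every outer leaf meets $\Int\tau$.
\end{lemma}

\begin{proof}
Let $L$ be a leaf of $\F_1$. By $(*)$, the set $L\setminus\bigcup_iB_i$ lies in a single outer leaf $\widehat L$. Every outer leaf is of this form, by Lemma~\ref{lem:plug}-(3). Let $W$ be the union of the leaves $L$ such that $\widehat L$ meets $\Int\tau$. This set is open and nonempty.

Let $W_i$ be the union of the leaves of $\F_1$ which meet $D^p\times\Int T_1\subset B_i$. The open sets $W_i$ cover $M$. Suppose that $W$ meets $W_i$. Then the points $x\in\Int T_1$ whose plaque in $B_i$ lies in $W$ form a nonempty open set. This set meets the $\Gamma$-orbit of every point of $\Int T_1$. For $\gamma\in\Gamma$, the spheres $\partial D^p\times\{x\}$ and $\partial D^p\times\{\gamma x\}$ lie in the same outer leaf. Hence $W_i\subset W$. Since $M$ is connected, $W=M$.
\end{proof}

In each $B_i$, choose one more ball $\Delta\subset\Int D^p$, disjoint from the balls $\Delta_P$. We call $\Delta\times T\subset B_i$ the {\em reserved box} of $B_i$. It is a box for $\F_2|_O$.

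For each plug $P$ in $B_i$, choose an embedded arc $c_P\subset\Int D^p$ from the centre $o_P$ to $\partial\Delta$. We take these arcs pairwise disjoint. We also require that $c_P$ avoids the balls of the other plugs, and that it meets $\Delta$ only at its endpoint, transversally.

\subsection{Fences}

\begin{definition}
Let $E\subset\Int T$ be a closed ball. A {\em fence} over $E$ issuing from $B_i$ is an embedding $F\colon[0,1]\times E\to O$ with the following properties.
\begin{enumerate}
\item Each path $t\mapsto F(t,x)$ lies in an outer leaf.
\item For $t$ near $0$ we have $F(t,x)=(c(t),x)$ in $B_i$, where $c$ leaves $\Delta$ transversally at $c(0)\in\partial\Delta$.
\item For $t$ near $1$ we have $F(t,x)=(c'(t),\psi(x))$ in a slight enlargement of $\tau$. Here $\psi\colon E\to\TT^q$ is an embedding, and $c'$ arrives transversally at $c'(1)\in\partial D^p$.
\item Apart from its two ends, $F$ avoids $\tau$ and all the reserved boxes.
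\end{enumerate}
We call $c(0)$ and $c'(1)$ the {\em initial} and {\em terminal points} of $F$.
\end{definition}

In the next lemma, it is important that the covering is chosen before the number of fences.

\begin{lemma}\label{lem:fences}
For each $i$ there is a finite family $\mathcal E_i$ of closed balls in $\Int T$, whose interiors cover $T_3$, with the following property. For any integer $n\geq 1$, we can choose $n$ fences issuing from $B_i$ over each $E\in\mathcal E_i$, for all $i$ at once, so that
\begin{enumerate}
\item all these fences are disjoint from each other and from the sets $c_P\times T$;
\item their terminal points are distinct, and in each $B_i$ their initial points are distinct from each other and from the endpoints of the arcs $c_P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i$ and $x_0\in T_3$. By Lemma~\ref{lem:outer} and $(*)$, the outer leaf of $\Delta\times\{x_0\}\subset B_i$ contains an embedded arc from $\partial\Delta\times\{x_0\}$ to $\partial\tau$. We can take it transverse to both, with interior avoiding $\tau$ and the reserved boxes. Thicken it in the leaf to a strip $[0,1]\times D^{p-1}$ with its ends on the same two spheres.

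The strip is compact and simply connected, so the nearby leaves contain copies of it which depend smoothly on a parameter $x$ close to $x_0$. Near the two ends we use the copies given by the product structures of $B_i$ and $\tau$, and we interpolate along the leaves. For a small ball $E$ around $x_0$, this gives an embedding
\[
\beta\colon[0,1]\times D^{p-1}\times E\longrightarrow O
\]
such that $\beta(\cdot,z,\cdot)$ is a fence for every $z\in D^{p-1}$.

By compactness, we obtain finitely many such maps $\beta$, together with compact sets $C_\beta$ in the interiors of their balls $E$. We can arrange that, for each $i$, the sets $C_\beta$ of the maps issuing from $B_i$ cover $T_3$.

We treat these maps one at a time. Let $\Omega$ be the union of the sets $c_P\times T$ and of the fences selected so far. It is compact, and it meets each outer leaf in a countable union of smooth arcs.

Let $\beta$ be the next map and let $x\in C_\beta$. Since $p-1\geq2$, the set of $z\in D^{p-1}$ for which $\beta([0,1]\times\{z\}\times\{x\})$ meets $\Omega$ has measure zero. Choose $z_x$ outside this set. Then $\beta([0,1]\times\{z_x\}\times E_x)$ avoids $\Omega$ for a small ball $E_x\subset E$ centred at $x$. Keep finitely many of these balls whose interiors cover $C_\beta$, and perturb the corresponding points $z_x$ so that they are distinct. The resulting fences are disjoint from each other and from $\Omega$. We add them to the selection.

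At the end, let $\mathcal E_i$ be the family of balls under the selected fences issuing from $B_i$. Given $n$, replace each selected fence by $n$ parallel ones, using distinct values of $z$ close to the original value. Then (1) still holds. For each $\beta$, the initial and terminal points are injective functions of $z$, so a generic choice gives (2).
\end{proof}

\subsection{The second family of plugs}
Fix $i$. Let $E_*\in\mathcal E_i$ be a ball whose interior contains the origin. Choose $h\in\Diff_0(\Int T_3)$ with
\[
h(T_2)\subset\Int E_*\;.
\]
By Lemma~\ref{lem:twists}, $h$ is a product of twists, each of which has its solid torus in the interior of a member of $\mathcal E_i$. Insert the corresponding twist plugs in the reserved box of $B_i$, using disjoint balls $\Delta_Q\subset\Int\Delta$. For each such plug $Q$, let $E_Q\in\mathcal E_i$ be a ball whose interior contains the solid torus $V_Q$.

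The plugs obtained for all $i$ form the {\em second family}. Let $\F_3$ be the resulting foliation. It agrees with $\F_2$ outside the reserved boxes, so the paths which make up a fence still lie in leaves.

Now apply Lemma~\ref{lem:fences} with $n$ larger than the total number of plugs. Give each plug in $B_i$ a fence of its own, issuing from $B_i$. A plug $Q$ of the second family gets a fence over $E_Q$, and a plug $P$ of the first family gets a fence over $E_*$. For $P$ in the first family, put $E_P=T_2$. Thus, for every plug of either family, the solid torus $V_P$ lies in $\Int E_P$.

\begin{lemma}\label{lem:psi}
For each plug $P$ of either family, there are a point $e_P\in\Int D^p\setminus\{0\}$ and an embedding $\Psi_P\colon[0,1]\times E_P\to M$ with the following properties.
\begin{enumerate}
\item We have $\Psi_P(0,x)=(o_P,x)$. The torus $S'_P=\{e_P\}\times\TT^q\subset\tau$ meets the image of $\Psi_P$ exactly in $\Psi_P(\{1\}\times E_P)$.
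\item For $x\in E_P\setminus V_P$, the path $t\mapsto\Psi_P(t,x)$ lies in a leaf of $\F_3$.
\item The sets $S'_P\cup\operatorname{Im}\Psi_P$ are disjoint from each other and from $S_0$.
\item The image of $\Psi_P$ meets no hole other than that of $P$, and it meets this hole only in points of the form $\Psi_P(t,x)=(y,x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each $B_i$, choose the following arcs in $\Delta$.
\begin{itemize}
\item For $Q$ in the second family, an arc $d_Q$ from the centre $o_Q$ to the initial point of the fence of $Q$. It must avoid the balls of the other plugs.
\item For $P$ in the first family, an arc $d_P$ from the endpoint of $c_P$ to the initial point of the fence of $P$. It must avoid the projections of the holes of the second family, and its holonomy must be $h$. Such an arc exists by Lemma~\ref{lem:plug}-(3).
\end{itemize}
All the endpoints are distinct and $p\geq3$. So, by general position, we can take these arcs embedded and pairwise disjoint, with interiors in $\Int\Delta$, without changing their holonomy. We also make them continue the arcs $c_P$ and the fences smoothly.

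In the factor $D^p$ of $\tau$, choose pairwise disjoint arcs $d'_P$ which avoid $0$. The arc $d'_P$ continues the fence of $P$ smoothly from its terminal point, and it ends at an interior point $e_P$.

For $Q$ in the second family and $x\in E_Q$, the path $\Psi_Q(\cdot,x)$ runs along $d_Q\times\{x\}$, then along the fence of $Q$, and then along $d'_Q\times\{\psi(x)\}$.

For $P$ in the first family and $x\in T_2$, the path $\Psi_P(\cdot,x)$ first runs along $c_P\times\{x\}$. It then follows the lift of $d_P$ to the leaf, which ends at the point $h(x)\in E_*$ of the fiber. It continues along the fence of $P$, and then along $d'_P\times\{\psi(h(x))\}$.

The pieces lie in the sets $c_P\times T$, $d_P\times T$, $d'_P\times\TT^q$ and in the fences. These sets meet each other only at the prescribed junctions. Hence each $\Psi_P$ is an embedding, and (1), (3) and (4) hold. Every piece lies in a leaf, except possibly the first one. The first piece lies in a leaf when $x\notin V_P$, by Lemma~\ref{lem:twistplug}-(3). This gives (2).
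\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tori}]
For each plug $P$, choose $\lambda_P\colon E_P\to[0,1]$ equal to $0$ near $V_P$ and to $1$ near $\partial E_P$. Let $S_P$ be obtained from $S'_P$ by replacing the ball $\Psi_P(\{1\}\times E_P)$ with
\[
\{\Psi_P(\lambda_P(x),x)\mid x\in E_P\}\;.
\]
This is an embedded torus isotopic to $S'_P$, so its normal bundle is trivial. It contains $\{o_P\}\times V_P$.

The torus $S_P$ is transverse to $\F_3$. Near $V_P$ it is a part of $\{o_P\}\times T$, which is a transversal by Lemma~\ref{lem:twistplug}-(3). Over $E_P\setminus V_P$ it is obtained from $S'_P$ by sliding along the leaves, by Lemma~\ref{lem:psi}-(2).

By Lemma~\ref{lem:psi}-(3), the tori $S_P$ and $S_0$ are pairwise disjoint. They also avoid $Z$. Indeed, by Lemma~\ref{lem:psi}-(4), $S_P$ can only meet the wall of $P$. That wall lies over $V_P$, and over $V_P$ the torus $S_P$ meets the hole only in $\{o_P\}\times V_P$.

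Finally, let $L$ be a leaf of $\F_3$ in $M\setminus Z$. By Lemma~\ref{lem:twistplug}-(4), either $L$ meets some $\{o_P\}\times V_P\subset S_P$, or it contains a point outside all the holes. In the second case, Lemma~\ref{lem:plug}-(3) shows that $L$ contains a point of $O$ outside the reserved boxes. By Lemma~\ref{lem:outer} and $(*)$, this point is joined to $\tau$ by a path in an outer leaf which avoids the reserved boxes. This path lies in $L$. So $L$ contains a plaque of $\tau$, and hence it meets $S_0$.

All the plugs lie in the boxes $B_i$, which can be taken as thin as we wish.
\end{proof}

\section{Cancellation of the mean curvature}\label{sec:5}

The next lemma is false for $q=1$, because the integral over the circle vanishes on all coboundaries of orientation-preserving diffeomorphisms.

\begin{lemma}\label{lem:coboundary}
There are a translation $R_a$ of $\TT^q$ and a diffeomorphism $\sigma$ of $\TT^q$ such that, with $h_1=R_a$ and $h_2=\sigma^{-1}R_a\sigma$, every $1$-form on $\TT^q$ can be written as
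\[
(h_1^*\eta_1-\eta_1)+(h_2^*\eta_2-\eta_2)\;,\qquad\eta_1,\eta_2\in\Omega^1(\TT^q)\;.
\]
\end{lemma}

\begin{proof}
Take $a$ Diophantine. By Fourier series, every smooth function of mean zero is of the form $v\circ R_a-v$ with $v$ smooth. Let $\mathcal C$ be the space of constant $(q-1)$-forms. Applying this fact to the coefficients of a $1$-form, we find that the image $I_1$ of $h_1^*-\id$ on $\Omega^1(\TT^q)$ is the annihilator of $\mathcal C$ for the pairing $\int\beta\wedge c$. Consequently, the image of $h_2^*-\id$ is $I_2=\sigma^*I_1$, which is the annihilator of $\sigma^*\mathcal C$.

Choose $\sigma$ so that its differential is the identity at one point and twice the identity at another. If $c$ and $\sigma^*c$ are both constant, then $c=2^{q-1}c$, so $c=0$. Thus $\mathcal C\cap\sigma^*\mathcal C=0$.

It follows that every linear form on the finite-dimensional space $\mathcal C\oplus\sigma^*\mathcal C$ is given by pairing with some $1$-form. Given $\beta$, choose a $1$-form $\beta_2$ which agrees with $\beta$ on $\mathcal C$ and vanishes on $\sigma^*\mathcal C$. Then $\beta_2\in I_2$ and $\beta-\beta_2\in I_1$.
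\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $M$ is connected. Apply Lemma~\ref{lem:torus} and then Proposition~\ref{prop:tori}. We obtain a foliation $\F_3$, a compact union of walls $Z$, and transverse tori $S_0,\dots,S_l$. Choose pairwise disjoint boxes $\tau_j=D^p\times\TT^q$ with centres $S_j$, thin enough to avoid $Z$.

In each $\tau_j$, insert two cap plugs in disjoint balls of $D^p$, with monodromies $h_1$ and $h_2$ as in Lemma~\ref{lem:coboundary}. For the second one, apply Lemma~\ref{lem:cap} after changing the coordinate on $\TT^q$ by $\sigma$. Let $\F'$ be the resulting foliation, and let $Z'$ be the union of $Z$ and the walls of the cap plugs. Fix $b\in\partial D^p$ and put $\widehat S_j=\{b\}\times\TT^q\subset\tau_j$. We check the three hypotheses of Proposition~\ref{prop:criterion} for $\F'$, $Z'$ and the transversals $\widehat S_j$.

The set $Z'$ is a disjoint union of finitely many walls. Each of them is a compact union of leaves of $\F'$ with a taut neighborhood, by Lemmas~\ref{lem:twistplug}-(2) and~\ref{lem:cap}-(2). This gives the first hypothesis.

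Take a point of $M\setminus Z'$. If it lies in some $\tau_j$, then its leaf reaches $\partial D^p\times\TT^q$, by Lemmas~\ref{lem:cap}-(3) and~\ref{lem:plug}-(3). Hence the leaf meets $\widehat S_j$. Otherwise, its leaf for $\F_3$ meets some $\tau_j$, by Proposition~\ref{prop:tori}. By $(*)$, the point is joined to $\partial\tau_j$ by a path in that leaf which avoids the interiors of all these boxes. This path lies in a leaf of $\F'$, which therefore meets $\widehat S_j$. This gives the second hypothesis.

By Lemma~\ref{lem:plug}-(3), $h_1$ and $h_2$ are holonomy diffeomorphisms of each $\widehat S_j$. So Lemma~\ref{lem:coboundary} gives the third hypothesis.

Therefore $\F'$ is taut. It is homotopic and concordant to $\F$, by Lemmas~\ref{lem:torus},~\ref{lem:twistplug}-(1) and~\ref{lem:cap}-(1). All the modifications took place in boxes whose total volume can be made arbitrarily small.
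\end{proof}

\end{document}
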